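\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{setting}{Setting}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\ep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

\begin{document}

\title{Regularity of optimal transport up to the light cone\\ on a globally hyperbolic spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study optimal transport between two nearby Cauchy hypersurfaces of a globally hyperbolic spacetime of dimension $n+1$, for a class of costs containing the negative Lorentzian distance and the quadratic cost $c_2$. Let $n\le 7$ and let the densities have Lipschitz logarithms. We show that causal relatedness alone forces the optimal coupling to be induced by a Lipschitz map, even if mass moves at the speed of light and no Kantorovich potential exists. Potentials are of class $C^{2,1/2}$ wherever the transport is timelike, and the lightlike part is laminated by hypersurfaces of this class. The Lipschitz estimate fails for every $n\ge 8$.
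\end{abstract}

\section{Introduction}

Given two probability measures $\mu,\nu$ and a cost function $c$, Kantorovich's problem is to find a minimizer for
\begin{align}
\inf\bigg\{\int c(x,y)\,d\pi(x,y)\mid \pi \text{ is a coupling of $\mu$ and $\nu$}\bigg\}. \label{MK}
\end{align}
A minimizer of the form $(\Id\times T)_\#\mu$ also solves the older problem of Monge, and $T$ is then called an optimal map.

For the squared Riemannian distance the theory has three levels. An optimal map exists if $\mu$ is absolutely continuous \cite{Brenier,McCann}. It is determined by the gradient of a potential, which is locally semiconvex \cite{FG}. Finally, one asks whether $T$ is continuous or smooth. This is true under convexity assumptions and a curvature condition on the cost \cite{Caffarelli,MTW}, and the latter is necessary \cite{Loeper}. In general, smoothness holds only outside a closed null set \cite{DF}.

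This paper addresses the third question on a globally hyperbolic spacetime $(M,g)$ of dimension $n+1$. Let $d$ be the Lorentzian distance. Fix a smooth Cauchy temporal function $\tau$ with $d\tau(v)\ge 2|v|_g$ for future-directed causal $v$. Then $M\cong\R\times\Sigma$, and we identify each level set $\Sigma_t=\{\tau=t\}$ with $\Sigma$. For $x\in\Sigma_0$ and $y\in\Sigma_t$, $t>0$, we have $d(x,y)\le t/2$, and we consider the cost
\begin{align}
c(x,y):=\begin{cases}-tF\big(d(x,y)/t\big),& (x,y)\in J^+,\\ \infty,& (x,y)\notin J^+.\end{cases}\label{cost}
\end{align}
Here $F:[0,\frac12]\to\R$ is smooth and concave, with $F(0)=0$ and $F'>0$. The choice $F(r)=r$ gives the cost $-d$, which in Minkowski space is the relativistic heat cost. The choice $F(r)=2r-r^2$ gives, up to an affine change, the cost $c_2(x,y)=(\tau(y)-\tau(x)-d(x,y))^2$ studied by Metsch \cite{Metsch}.

Let us recall what is known. Transport between spacelike hyperplanes was proposed by Brenier \cite{Brenierrel} and developed in \cite{MP,BP,BPP,LPZ}. The problem on general spacetimes goes back to Eckstein and Miller \cite{EM} and Suhr \cite{Suhr}, and it underlies the synthetic theory of timelike Ricci curvature \cite{McCann2,MS,CM}. For the cost $-d$, Suhr proved existence and uniqueness of a measurable optimal map between hypersurfaces. He also showed that the direction of transport at intermediate points is $\frac12$-H\"older continuous, and that this exponent is optimal for general measures.

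Kell and Suhr \cite{Kell} constructed weak Kantorovich potentials for \emph{strictly timelike} pairs, that is, pairs admitting a coupling supported in $I^+$. They also showed that potentials need not exist for pairs that are merely \emph{causally related}, that is, admit a coupling concentrated on $J^+$. Moreover, an optimal coupling of a strictly timelike pair may approach the light cone. Metsch \cite{Metsch,Metsch2} proved that, if a weak potential exists, $\mu$ is absolutely continuous on $M$ and the supports are disjoint, then the potential is locally semiconvex on an open set of full measure. In \cite{Metsch2} he gave examples of discontinuous potentials.

The common obstacle is that $c$ is singular along the light cone, so the linearized Monge--Amp\`ere equation degenerates there. To our knowledge, no continuity theorem for optimal maps is available for $n\ge2$ when the transport may reach the cone. Our main result provides one for short times.

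\begin{theorem}\label{main}
Let $n\le7$. Let $O\subseteq\Sigma$ be a coordinate domain, $O'\Subset O$ a ball and $\Lambda>0$. There are $t_0,C>0$ with the following property. Let $0<t\le t_0$, and let $\mu,\nu$ be causally related probability measures on $\Sigma_0,\Sigma_t$. Assume that in $O$ they have positive densities $\rho_0,\rho_1$ with $\Lip(\log\rho_i)\le\Lambda$. Let $\pi$ be an optimal coupling and put $\ell:=\sqrt t$.
\begin{enumerate}[(i)]
\item Over $O'$, the support of $\pi$ is the graph of a map $T$, and
\begin{align*}
\Lip(T-\Id)+\Lip\big(d(\cdot,T(\cdot))\big)\le Ct/\ell .
\end{align*}
\item On the open set $\Omega_+:=\{x\in O'\mid d(x,T(x))>0\}$, the map $T$ is locally $C^{1,1/2}$. Every weak Kantorovich potential $\varphi$ is locally $C^{2,1/2}$ on $\Omega_+$, and $d_x\varphi=-\partial_xc(x,T(x))$ everywhere on this set.
\item The set $\Omega_0:=O'\setminus\Omega_+$ is laminated by $C^{2,1/2}$ hypersurfaces. More precisely, each point of $\Omega_0$ is the center of a hypersurface $S$ of radius $\ell/C$ and curvature at most $C/\ell$, all of whose points are transported along null geodesics orthogonal to $S$. Two such hypersurfaces agree near any common point.
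\end{enumerate}
If the densities are smooth, so are $T_{|\Omega_+}$, $\varphi_{|\Omega_+}$ and the hypersurfaces $S$. If in addition to the basic assumptions $\Lip(\nabla\log\rho_0)\le\Lambda$ and $\|\log(\rho_1/\rho_0)\|_{C^{0,1}(O)}\le\Lambda t$, then (i)--(iii) hold with $\ell=1$.
\end{theorem}

Nothing is assumed about the measures outside $O$, about the curvature of $g$, or about the existence of a potential. Although $t$ is small, the velocity of the transport need not be: any part of the mass may travel at the speed of light. On a closed hypersurface the theorem determines exactly when this happens.

\begin{corollary}\label{closed}
Let $n\le7$, let $\Sigma$ be compact and $\Lambda>0$. There is $t_0>0$ such that the following holds for $0<t\le t_0$ and all causally related $\mu,\nu$ on $\Sigma_0,\Sigma_t$ whose densities with respect to a fixed Riemannian volume are positive and satisfy $\Lip(\log\rho_i)\le\Lambda$.
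\begin{enumerate}[(i)]
\item The optimal coupling is unique and induced by a bi-Lipschitz homeomorphism $T$.
\item We have $d(x,T(x))>0$ for all $x$ if and only if $(\mu,\nu)$ is strictly timelike. In this case $T$ is a $C^{1,1/2}$ diffeomorphism and there is a Kantorovich potential of class $C^{2,1/2}$. Both are smooth if the densities are.
\end{enumerate}
\end{corollary}

For a product metric $g=\frac14(-d\tau^2+g_\Sigma)$, causal couplings are those with displacement at most $t$. Taking $t=W_\infty(\mu,\nu)$, we obtain in particular a bi-Lipschitz solution of the Riemannian $L^\infty$ transport problem whenever $W_\infty(\mu,\nu)\le t_0$.

The bound on the dimension cannot be improved.

\begin{theorem}\label{eight}
Let $n\ge8$ and let $M$ be Minkowski space, $g=\frac14(-d\tau^2+|dx|^2)$. There is $\alpha>0$ such that, for every small $t$, there exist causally related, compactly supported $\mu,\nu$ on $\Sigma_0,\Sigma_t$ with the same positive constant density on $B_1$, and an optimal coupling whose support over $B_{1/2}$ is not the graph of a map $T$ with $\Lip(T-\Id)\le\alpha$.
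\end{theorem}

Some restriction on $t$ is also needed. The relativistic heat cost violates the Ma--Trudinger--Wang condition already for $n=2$ \cite{QZ}, so Loeper's construction \cite{Loeper} applies; see \cite{QT,Wu} for recent singular examples. We do not treat the costs $-d^q$ with $q<1$, or measures that are spread out in time. Theorem \ref{eight} disproves the estimate, but does not assert that $T$ is discontinuous.

The number seven comes from minimal hypersurfaces. We add one space dimension and replace the potential by a closed set, which plays the role of its subgraph and exists even when the potential does not. We call it a \emph{horizon}. It is obtained from Rockafellar's chains, used as in \cite{Kell}, and it gives equality in Hall's condition for causal couplings \cite{EM,Suhr}. At scales much larger than $t$, horizons approximate minimizers of an anisotropic perimeter. Lorentz invariance makes this perimeter isotropic in the original $n$ directions, so Simons' theorem applies. We then prove that flat horizons are $C^{2,1/2}$, uniformly in $t$, and compare two nested horizons by Harnack's inequality.

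Several ingredients have precedents. In the flat case with $c=-d$, horizons minimize the Minkowski-type perimeter of Cesaroni, Dipierro, Novaga and Valdinoci \cite{CDNV}. They proved density estimates and asked for a regularity theory. The convergence of such functionals to a perimeter is due to \cite{CLL}. Our improvement of flatness is modelled on Savin's method \cite{Savin}, and the use of Harnack's inequality between leaves on Solomon's work on minimal foliations \cite{Solomon}. Theorem \ref{eight} is a discrete version of the subcalibration argument for the Simons cone \cite{BDG,DP}.

Section 2 fixes notation, and Section 3 constructs horizons. Section 4 shows that they are flat, and Section 5 that flat horizons are regular. Theorem \ref{main} and Corollary \ref{closed} are proved in Section 6, and Theorem \ref{eight} in Section 7. The appendix contains two auxiliary results which do not involve transport.

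\section{Preliminaries}

\subsection*{Spacetimes}

We write $p\le q$ and $p\ll q$ for the causal and chronological relations. The set $J^+$ is closed, $I^+$ is open and $d$ is continuous \cite{ONeill}. A function $\tau$ as above exists by \cite{BS}. Its gradient flow gives a splitting
\begin{align*}
g=-\beta^2d\tau^2+g_\tau,\qquad 0<\beta\le\tfrac12 .
\end{align*}
The function $\sigma(p,q):=-g_p(\exp_p^{-1}q,\exp_p^{-1}q)$ is smooth near the diagonal. For nearby points with $\tau(q)>\tau(p)$ we have $p\le q$ if and only if $\sigma\ge0$, and then $d=\sqrt\sigma$. In coordinates, Taylor's formula gives
\begin{align}
t^{-2}\sigma\big((0,x),(t,x+tv)\big)=\beta(0,x)^2-g_0(x)(v,v)+O(t),\label{taylor}
\end{align}
locally uniformly in $(x,v)$ and together with all derivatives in these variables.

\subsection*{Optimal transport}

The cost \eqref{cost} is lower semicontinuous and bounded on $J^+$. Hence causally related measures have an optimal coupling $\pi$, and $\pi$ is concentrated on a $c$-cyclically monotone set \cite[Section 6.1]{AGS}. By approximation, points $(x^j,y^j)\in\supp\pi$, $0\le j\le k$, satisfy
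\begin{align}
\sum_j c(x^j,y^j)\le\sum_j c(x^j,y^{j+1})\quad\text{provided that } x^j\ll y^{j+1}\text{ for all } j,\label{mono}
\end{align}
where $y^{k+1}:=y^0$.

A \emph{weak Kantorovich potential}, called a $\pi$-solution in \cite{Metsch}, is a function $\varphi:\Sigma_0\to[-\infty,\infty]$ with two properties. First, $\varphi(x)=\sup\{\psi(y)-c(x,y)\mid y\in\Sigma_t,\ x\le y\}$ for some $\psi$. Second, for $\pi$-a.e.\ $(x,y)$ the value $\varphi(x)$ is finite and $x$ minimizes $\varphi+c(\cdot,y)$ on $J^-(y)\cap\Sigma_0$.

We have $F'(r)-rF''(r)>0$ on $[0,\frac12]$. By cutting off $F''$ just outside this interval, we extend $F$ to a diffeomorphism of $\R$ which keeps this property and is affine near $\pm\infty$. Let $G:=F^{-1}$. Then $G^2$ is smooth and uniformly convex, because $(G^2)''\circ F=2(F'-rF'')/(F')^3$.

\section{Horizons and normalized charts}

\begin{setting}
In Sections 3--6, $\mu,\nu,\pi,\ell$ are as in Theorem \ref{main}, and $m:=n+1$. Constants $C$ depend only on $g,\tau,F,O,O',\Lambda$. We write $|\cdot|$ for Lebesgue measure.
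\end{setting}

Let $e_s$ be the direction of the second factor of $\Sigma\times\R$. For $z=(x,s)\in\Sigma_0\times\R$ and $w=(y,s')\in\Sigma_t\times\R$ define
\begin{align*}
z\preceq w\quad:\Longleftrightarrow\quad x\le y\ \text{ and }\ F\big(-d(x,y)/t\big)\le\frac{s'-s}{t}\le F\big(d(x,y)/t\big).
\end{align*}
We write $z\prec w$ if both inequalities are strict, which forces $x\ll y$. The sets $U(z):=\{w\mid z\prec w\}$ and $V(w):=\{z\mid z\prec w\}$ are open. Let $\Pi$ be the image of $\pi\otimes ds$ under
\begin{align*}
(x,y,s)\mapsto\big((x,s),(y,s-c(x,y))\big),
\end{align*}
and let $\Gamma:=\supp\Pi$. The marginals of $\Pi$ are $\mu\otimes ds$ and $\nu\otimes ds$, and $z\preceq w$ on $\Gamma$.

\begin{definition}
A \emph{horizon} is a pair $(A,K)$ of closed subsets of $\Sigma\times\R$ such that:
\begin{enumerate}[(H1)]
\item $K^c=\bigcup_{z\in A}U(z)$ and $A^c=\bigcup_{w\in K}V(w)$.
\item If $(z,w)\in\Gamma$, then $z\in A$ or $w\in K$.
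\item $A-ae_s\subseteq A$ for all $a>0$.
\end{enumerate}
The horizon \emph{passes through} $(z,w)\in\Gamma$ if $z\in A$ and $w\in K$.
\end{definition}

By (H2), mass arriving in $K^c$ comes from $A$, and mass leaving $A^c$ goes to $K$.

\begin{lemma}\label{exist}
Given $(z_0,w_0),(z_1,w_1)\in\Gamma$, there are horizons $(A_i,K_i)$ passing through $(z_i,w_i)$ such that $A_0\subseteq A_1$ or $A_1\subseteq A_0$.
\end{lemma}

\begin{proof}
Let $\mathcal U_i$ be the smallest set which contains $U(z_i-ae_s)$ for all $a\ge0$ and obeys the rule
\begin{align}
(z,w)\in\Gamma,\ w\in\mathcal U\ \Longrightarrow\ U(z)\subseteq\mathcal U.\label{rule}
\end{align}
It is a union of sets $U(z)$, and it is stable under translation by $-ae_s$, $a\ge0$. Any set $\mathcal U$ with these two properties which obeys \eqref{rule} defines a horizon by $K:=\mathcal U^c$ and $A:=\{z\mid U(z)\subseteq\mathcal U\}$.

We claim that $w_i\notin\mathcal U_i$. Otherwise there are $a\ge 0$ and $(z^j,w^j)\in\Gamma$, $0\le j\le k$, with $(z^0,w^0)=(z_i,w_i)$, $z^0-ae_s\prec w^1$ and $z^j\prec w^{j+1}$ for $j\ge1$, where $w^{k+1}:=w^0$. Their last coordinates satisfy
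\begin{align*}
s(w^{j+1})-s(z^j)<-c(x^j,y^{j+1}),\qquad s(w^j)-s(z^j)=-c(x^j,y^j).
\end{align*}
Summing over $j$ contradicts \eqref{mono}.

If $w_1\in\mathcal U_0$, then $\mathcal U_1\subseteq\mathcal U_0$, and so $w_0\notin\mathcal U_1$. After exchanging the indices if necessary, we may therefore assume $w_0\notin\mathcal U_1$. The sets $\mathcal U_0\cup\mathcal U_1$ and $\mathcal U_1$ define the required horizons.
\end{proof}

We now rescale. A \emph{model} is one of the uniformly concave functions
\begin{align}
\theta(v,v_s)=\beta(0,x_0)^2-g_0(x_0)(v,v)-G(v_s)^2,\qquad x_0\in\overline{O'},\label{model}
\end{align}
on $\R^m$, or its image under a linear change of variables of bounded distortion. Its \emph{body} $W:=\{\theta\ge0\}$ is smooth and uniformly convex. Let $\Psi(\omega):=\max_{v\in W}\langle\omega,v\rangle$. Fix a large constant $R$ with $B_{2/R}\subseteq W\subseteq B_{R/2}$ for all models.

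\begin{definition}
An affine chart on $O\times\R$ is \emph{$\delta$-normalized}, with model $\theta$ and step $h\in(0,\delta]$, if the following holds on $B_{1/\delta}\subseteq\R^m$.
\begin{enumerate}[(i)]
\item Related points have distance at most $Rh$. There is a smooth function $\Theta$ with $\|\Theta-\theta\|_{C^4(B_{1/\delta}\times\R^m)}\le\delta$ such that $z\preceq w$, resp.\ $z\prec w$, if and only if $\Theta(z,\frac{w-z}{h})\ge0$, resp.\ $>0$.
\item The marginals of $\Pi$ have positive continuous densities $f_0,f_1$, and
\begin{align*}
\kappa(z,v):=\frac1h\log\frac{f_1(z+hv)}{f_0(z)},\qquad |v|\le R,
\end{align*}
has $C^{0,1}$ norm at most $\delta$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{chart}
For every $\delta>0$ there are $\lambda,t_0>0$ such that, for $t\le t_0$ and $z_0=(x_0,s_0)\in O'\times\R$, the chart $z\mapsto(z-z_0)/(\lambda\ell)$ is $\delta$-normalized with model \eqref{model} and step $h=t/(\lambda\ell)$.
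\end{lemma}

\begin{proof}
Causal curves have bounded coordinate speed near $\overline{O'}$. The relation $\preceq$ is given by $t^{-2}\sigma-G((s'-s)/t)^2\ge0$. By \eqref{taylor}, this function differs from $\theta$ by $O(\lambda\ell/\delta+t)$ in $C^4$ for bounded $v$. We cut off the difference where $\theta<-1$. This gives (i) if first $\lambda$ and then $t_0$ are small.

Let $\ell=\sqrt t$. By causality $\mu(B_{\sqrt t}(x))\le\nu(B_{\sqrt t+Ct}(x))$, and the same holds with $\mu$ and $\nu$ exchanged. Hence $|\log(\rho_1/\rho_0)|\le C\sqrt t$ near $\overline{O'}$, and so $|\kappa|\le C\lambda$. The Lipschitz constant of $\kappa$ is at most $C\lambda\ell/h=C\lambda^2$. Under the stronger assumptions, with $\ell=1$, write
\begin{align*}
\kappa=\frac\lambda t\Big(\log\frac{\rho_1}{\rho_0}(x+tv)+\log\rho_0(x+tv)-\log\rho_0(x)\Big).
\end{align*}
Again $\|\kappa\|_{C^{0,1}}\le C\lambda$.
\end{proof}

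From now on we work in a $\delta$-normalized chart with $\delta$ small, and all statements refer to $B_{1/(2\delta)}$. We will use four elementary facts.

\begin{enumerate}[(a)]
\item Since $\Theta(z,\frac{w-z}h)$ is uniformly concave in $z$ and in $w$, the sets $U(z)$ and $V(w)$ are uniformly convex at scale $h$. Their closures are given by $\preceq$. With $h_\pm:=(1\pm C\delta)h$,
\begin{align*}
z+h_-W\subseteq U(z)\subseteq z+h_+W,\qquad w-h_-W\subseteq V(w)\subseteq w-h_+W.
\end{align*}
In particular $A\subseteq K^c$ for every horizon.

\item If all mass arriving in a Borel set $D_1$ comes from $D_0$, then
\begin{align}
|D_1|=\int\frac{1_{D_1}(w)}{f_1(w)}\,d\Pi\le e^{\delta h}\int\frac{1_{D_0}(z)}{f_0(z)}\,d\Pi=e^{\delta h}|D_0|.\label{vol}
\end{align}
The same holds with the two marginals exchanged.

\item By (H1) and compactness, each $z\in\partial A$ lies on $\partial V(w)$ for some $w\in K$. As $V(w)$ is convex and misses $A$, the point $z$ is not a density point of $A$. Thus $|\partial A|=0$, and likewise $|\partial K|=0$.

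\item For each $z$ and each unit vector $\omega$ there is exactly one $v=Y(z,\omega)$ such that $z\in\partial V(z+hv)$, with inner normal $\omega$. Indeed, the equations for $v$ are $\Theta=0$ and $-\Theta_v+h\Theta_z\in\R_+\omega$. They are a small perturbation of the equations defining the inverse Gauss map $\nabla\Psi$ of $W$. The implicit function theorem also gives
\begin{align}
\|Y-\nabla\Psi\|_{C^3}\le C\delta.\label{Y}
\end{align}
\end{enumerate}

\section{Flatness of horizons}

\begin{lemma}\label{density}
Let $(A,K)$ be a horizon and $Ch\le r\le1$. If $z\in A$, then $|A\cap B_r(z)|\ge r^m/C$. If $z\in\overline{A^c}$, then $|B_r(z)\setminus A|\ge r^m/C$.
\end{lemma}

\begin{proof}
Let $z\in A$ and $a(r):=|A\cap\overline B_r(z)|^{1/m}$. The set $(A\cap\overline B_r(z))+B_{h/R}$ lies in $K^c$, so it receives its mass from $A\cap\overline B_{r+2Rh}(z)$. The Brunn--Minkowski inequality and \eqref{vol} give
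\begin{align*}
a(r)+h/C\le e^{\delta h}a(r+2Rh).
\end{align*}
For $r\le1$ and small $\delta$ this yields $a(r+2Rh)\ge a(r)+h/(2C)$, and the first claim follows by iteration. Reversing time gives the same estimate for $K$. Since $K\subseteq A^c$ and each point of $\overline{A^c}$ is within distance $Rh$ of $K$, the second claim follows.
\end{proof}

A set $E\subseteq\R^m$ of locally finite perimeter is a \emph{$\Psi$-minimizer} if it minimizes $\int_{\partial^*E}\Psi(\omega_E)\,d\mathcal H^{m-1}$ under compact perturbations. Here $\omega_E$ is the outer normal.

\begin{proposition}\label{flat}
Let $n\le7$. For every $\ep>0$ there is $\delta>0$ such that, in a $\delta$-normalized chart with model \eqref{model}, every horizon with $\partial A\cap B_\delta\ne\emptyset$ satisfies
\begin{align*}
\{\langle z,\omega\rangle<-\ep\}\cap B_{1/\ep}\subseteq A\cap B_{1/\ep}\subseteq\{\langle z,\omega\rangle\le\ep\}
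\end{align*}
for some unit vector $\omega$. Here the chart is as in Lemma \ref{chart}.
\end{proposition}

\begin{proof}
Consider any sequence of such horizons with $\delta\to0$. We omit the index and assume that the models converge. By Lemma \ref{density} it suffices to show that a subsequence of the sets $A$ converges in $L^1_{loc}$ to a half-space with $0$ on its boundary.

\medskip\noindent\textbf{Step 1: A calibration.}
The measure $\Pi':=f_0(z)^{-1}\Pi$ has first marginal $dz$, and its second marginal has density $1+O(\delta h)$. Let $X_\delta(z)$ be the conditional mean of $(w-z)/h$ given $z$. It lies in $(1+C\delta)W$. For $\xi\in C_c^\infty(\R^m)$,
\begin{align*}
\int\langle\nabla\xi,X_\delta\rangle\,dz=\frac1h\int\big(\xi(w)-\xi(z)\big)\,d\Pi'+O(h)=O(\delta).
\end{align*}
Along a subsequence, $X_\delta$ therefore converges weakly$^*$ to a field $X$ with $\dv X=0$ and values in the limit body $W$.

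\medskip\noindent\textbf{Step 2: Perimeter bound.}
Let $\xi\ge0$. By (H2),
\begin{align*}
\int_{K^c}\xi\le e^{\delta h}\int 1_A(z)\xi(w)\,d\Pi'=\int_A\xi+h\int_A\langle\nabla\xi,X_\delta\rangle+o(h).
\end{align*}
Let $\gamma$ be the gauge of $W$ and put $v_\delta(z):=\big(1-\min_{a\in A}\gamma(z-a)/h_-\big)_+$. Then $1_A\le v_\delta\le1_{K^c}$ and $\Psi(-\nabla v_\delta)\le 1_{K^c\setminus A}/h_-$ almost everywhere. Consequently
\begin{align*}
\int\xi\,\Psi(-\nabla v_\delta)\le\frac1{h_-}\int_{K^c\setminus A}\xi\le\int_A\langle\nabla\xi,X_\delta\rangle+o(1).
\end{align*}
So $v_\delta$ is locally bounded in $BV$, and $v_\delta-1_A\to0$ in $L^1_{loc}$. Along a subsequence $1_A\to1_E$ in $L^1_{loc}$. By lower semicontinuity,
\begin{align}
\int_{\partial^*E}\xi\,\Psi(\omega_E)\le\int_E\langle\nabla\xi,X\rangle.\label{cal}
\end{align}

\noindent\textbf{Step 3: Conclusion.}
Let $E'$ have locally finite perimeter and agree with $E$ outside a compact subset of the interior of $\{\xi=1\}$. The right side of \eqref{cal} equals $\int_{E'}\dv(\xi X)$. Mollifying $X$, we see that this is at most $\int_{\partial^*E'}\xi\,\Psi(\omega_{E'})$. Hence $E$ is a $\Psi$-minimizer. It inherits (H3), and $0\in\partial E$ by Lemma \ref{density}. For the model \eqref{model}, $\Psi(\cdot,0)$ is a Euclidean norm on $\R^n$. By Proposition \ref{bernstein}, $E$ is a half-space.
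\end{proof}

\section{Regularity of flat horizons}

This section is valid in every dimension. We write $z=(z',z_m)$, and $B'_r$ denotes a ball in $\R^n$. Given the direction $\omega$ of Proposition \ref{flat}, a linear change of variables of bounded distortion maps $\{\langle z,\omega\rangle<0\}$ to $\{z_m<0\}$ and achieves
\begin{align}
\nabla\Psi(e_m)=e_m,\qquad \partial_i\partial_j\Psi(e_m)=\delta_{ij}\quad(i,j\le n).\label{norm}
\end{align}
The new chart is $C\delta$-normalized. The direction $e_m$ is in general different from $e_s$.

\begin{setting}
In this section $\ep$ is small, the chart is $\delta$-normalized with $\delta\le\ep^2$, and \eqref{norm} holds. The horizon $(A,K)$ is \emph{flat}, meaning that
\begin{align*}
\{z_m<-\ep/2\}\subseteq A\subseteq\{z_m\le\ep/2\}\quad\text{inside } B'_3\times(-3,3).
\end{align*}
\end{setting}

For $x\in B_3'$ let $u^+(x)$ and $u^-(x)$ be the largest and smallest height of a point of $\partial A$ on $\{x\}\times(-3,3)$. Then $u^+$ is upper and $u^-$ is lower semicontinuous. We do not yet know that they agree. We first derive the equation they solve, and then show that the set $Z:=\{u^+\ne u^-\}$ is small.

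For $\psi\in C^2$ put $\zeta(z):=z_m-\psi(z')$ and
\begin{align*}
\Phi(z):=z+hY\Big(z,\frac{\nabla\zeta(z)}{|\nabla\zeta(z)|}\Big).
\end{align*}
At the point $z=(x,\psi(x))$ define
\begin{align*}
\F[\psi](x):=-\frac1h\log\frac{f_1(\Phi(z))\det D\Phi(z)}{f_0(z)}.
\end{align*}
This is a function $\F(M,p,z)$ of $M=D^2\psi(x)$, $p=\nabla\psi(x)$ and $z$. For $|M|,|p|\le1$, estimate \eqref{Y} and the bound on $\kappa$ give
\begin{align*}
\F(M,p,z)=\sum_{i,j\le n}\partial_i\partial_j\Psi(-p,1)M_{ij}+\mathcal E(M,p,z),\qquad\|\mathcal E\|_{C^{0,1}}\le C\delta .
\end{align*}
Apart from the term $\kappa(z,Y)$, which does not involve $M$, the function $\F$ is bounded in $C^2$. By \eqref{norm}, if $|M|,|\tilde M|,|p|,|\tilde p|\le\sqrt\ep$, then
\begin{align}
\big|\F(M,p,z)-\F(\tilde M,\tilde p,\tilde z)-\operatorname{tr}(M-\tilde M)\big|\le C\sqrt\ep\,\big(|M-\tilde M|+|p-\tilde p|\big)+C\delta|z-\tilde z|.\label{lin}
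\end{align}

\begin{lemma}\label{visc}
Let $\bar x\in B_2'$ and let $\psi\in C^2$ have norm at most $1$ on $B'_{6Rh}(\bar x)$. If $\psi\ge u^+$ on this ball with equality at $\bar x$, then $\F[\psi](\bar x)\ge0$. If $\psi\le u^-$ on this ball with equality at $\bar x$, then $\F[\psi](\bar x)\le0$.
\end{lemma}

\begin{proof}
Let $\bar z:=(\bar x,\psi(\bar x))\in\partial A$. We subtract $|z-\bar z|^4$ from $\zeta$ in the first case and add it in the second. This makes the contact strict and does not change $\Phi(\bar z)$ or $D\Phi(\bar z)$.

Since $D\Phi=I+O(h)$, the map $\Phi$ is injective, and each $w\in B_{3Rh}(\bar z)$ equals $\Phi(z)$ for some $z\in B_{4Rh}(\bar z)$. Let $\omega$ be the direction of $\nabla\zeta(z)$. By uniform convexity, $\langle\omega,\tilde z-z\rangle\ge|\tilde z-z|^2/(Ch)$ for $\tilde z\in\overline{V(w)}$. As $D^2\zeta$ is bounded, $z$ minimizes $\zeta$ on $\overline{V(w)}$. With $\zeta^*:=\zeta\circ\Phi^{-1}$ this says
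\begin{align}
\tilde z\preceq w\ \Longrightarrow\ \zeta^*(w)\le\zeta(\tilde z).\label{HJ}
\end{align}

In the first case, for small $a>0$ put
\begin{align*}
D_0:=A\cap B_{4Rh}(\bar z)\cap\{\zeta>-a\},\qquad D_1:=K^c\cap B_{3Rh}(\bar z)\cap\{\zeta^*>-a\}.
\end{align*}
The set $D_0$ shrinks to $\bar z$ as $a\to0$. The set $D_1$ is open, and it is nonempty because $\Phi(\bar z)\in\overline{U(\bar z)}$. By (H2) and \eqref{HJ}, $D_1$ receives its mass from $D_0$. In particular $|D_0|>0$. Also $\Phi(D_0)\subseteq D_1\cup\partial K$, and $|\partial K|=0$. Hence
\begin{align*}
\int_{D_0}f_1(\Phi)\det D\Phi\le\int_{D_1}f_1\le\int_{D_0}f_0 .
\end{align*}
Dividing by $|D_0|$ and letting $a\to0$ proves the first claim.

In the second case put $D_0:=A^c\cap B_{4Rh}(\bar z)\cap\{\zeta<a\}$. This set is open, nonempty, and shrinks to $\bar z$. Its mass goes to $D_1:=K\cap B_{3Rh}(\bar z)\cap\{\zeta^*<a\}$. If $\Phi(z)\in D_1$, then $z\in\overline{V(\Phi(z))}\subseteq\overline{A^c}$, so $z\in D_0\cup\partial A$. Therefore $\int_{D_0}f_0\le\int_{D_0}f_1(\Phi)\det D\Phi$, and we conclude as before.
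\end{proof}

\begin{lemma}\label{gap}
Let $x_0\in B_1'$ and $10Rh\le r\le1$. Suppose that $|u^\pm-a|\le H$ on $B'_{2r}(x_0)$, where $|a|,H\le\frac14$. Then
\begin{align*}
|Z\cap B_r'(x_0)|\le C\Big(\delta+\frac{H+h}{r}\Big)r^n.
\end{align*}
If $H\le h/C$, then $Z\cap B'_r(x_0)=\emptyset$.
\end{lemma}

\begin{proof}
All discs in this proof are centered at $x_0$ unless stated otherwise. Let $b(x)$ be the length of $K^c\setminus A$ on $\{x\}\times(-2,2)$. By \eqref{norm}, $e_m\in W\subseteq\{v_m\le1\}$. So this set contains the heights in $(u^+,u^++h_-)$, and
\begin{align}
h_-\le b\le2H+h_+\quad\text{on }B'_{3r/2}.\label{b}
\end{align}

\noindent\textbf{Step 1: The mean of $b$.}
Let $Q:=B'_{3r/2}\times(a-H,2)$ and $Q':=B'_{3r/2+Rh}\times(a-H-h_+,3)$. The set $K^c\cap Q$ receives its mass from $A\cap Q'$, and
\begin{align*}
|A\cap Q'|\le|A\cap Q|+h_+|B'_{3r/2}|+Chr^{n-1}(H+h).
\end{align*}
Since $\int_{B'_{3r/2}}b=|K^c\cap Q|-|A\cap Q|$, estimate \eqref{vol} gives
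\begin{align}
\int_{B'_{3r/2}}(b-h_-)\le Chr^n\Big(\delta+\frac{H+h}r\Big).\label{mean}
\end{align}

\noindent\textbf{Step 2: An overhang.}
Let $x\in Z\cap B_r'$. We claim that there are $q\in A$ above $x$ and $w\in K$ such that $q\in\partial V(w)$ and the ray $q+[0,\infty)e_m$ misses $V(w)$.

Suppose first that the segment from $(x,u^-)$ to $(x,u^+)$ lies in $A$. Let $q$ be its lower endpoint and choose $w$ by fact (c). The ray misses $V(w)$ by convexity. Otherwise the segment contains a point $q\in A$ which is a limit of points $q_j\notin A$ vertically below it. Choose $w_j\in K$ with $q_j\in V(w_j)$. By convexity the ray misses each $V(w_j)$, and we let $w$ be a limit point of $(w_j)$.

\medskip\noindent\textbf{Step 3: An overhang increases $b$.}
The vector $\xi:=(w-q)/h$ is within $C\delta$ of $\partial W$. Moreover $|\xi-e_m|\ge1/C$, since otherwise $q+\frac h2e_m\in V(w)$. By uniform convexity, $W$ contains the $4\alpha$-neighborhood of the segment from $\xi/2$ to $(\xi+e_m)/2$, for a constant $\alpha>0$.

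Let $p:=(q+w)/2$ and consider a vertical line within distance $\alpha h$ of $p$. On this line, measuring heights from $p_m$ in units of $h$,
\begin{align*}
U(q)\supseteq(-\alpha,\tfrac12+\alpha),\qquad V(w)\supseteq(-\tfrac12-\alpha,\alpha).
\end{align*}
Recall that $U(q)\subseteq K^c$ and $V(w)\subseteq A^c$. The point of height $u^+$ lies below or above the second interval. If it lies below, then $(\frac12-\alpha,\frac12+\alpha)$ is contained in $K^c\setminus A$ and is disjoint from the segment $(u^+,u^++h_-)$. If it lies above, the same is true of $(-\alpha,\alpha)$. In both cases $b\ge h_-+2\alpha h$.

Thus each point of $Z\cap B_r'$ is within distance $Rh$ of a disc of radius $\alpha h$ on which $b\ge h_-+2\alpha h$. By Fubini's theorem,
\begin{align*}
|Z\cap B_r'|\le C\,\big|\{b\ge h_-+2\alpha h\}\cap B'_{3r/2}\big|,
\end{align*}
and \eqref{mean} gives the first assertion. The second follows from \eqref{b}.
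\end{proof}

\begin{proposition}\label{reg}
If $\ep$ is sufficiently small, then $u^+=u^-=:u$ on $B_1'$, and
\begin{align*}
\|u\|_{C^{2,1/2}(B_1')}\le C\ep,\qquad\F[u]=0 .
\end{align*}
\end{proposition}

\begin{proof}
Fix a point of $B_1'$ and translate it to the origin. We will choose $\eta\in(0,\frac14)$ small, then $N$ large, and then $\ep$ small. Constants $C_*$ may depend on $\eta$ and $N$. With $r_k:=\eta^k$, we construct quadratic polynomials $P_k$ such that
\begin{align}
|u^\pm-P_k|\le\ep r_k^{5/2}\ \text{ and }\ |P_{k+1}-P_k|\le C\ep r_k^{5/2}\ \text{ on }\overline{B}'_{r_k},\qquad\F[P_k](0)=0.\label{ind}
\end{align}
By \eqref{lin} and the intermediate value theorem, we can take $P_0=b_0|x|^2$ with $|b_0|\le C\delta$.

Suppose that $P_0,\dots,P_k$ are given, and put $r:=r_k$. Summing the increments, we get $\|P_k\|_{C^2(B_2')}\le C\ep$ and
\begin{align}
|u^\pm-P_k|\le C_*\ep\max\{|x|,r\}^{5/2}\quad\text{on }B_2'.\label{growth}
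\end{align}
We check the hypotheses of Lemma \ref{harm} for
\begin{align*}
v^\pm(X):=\frac{(u^\pm-P_k)(rX)}{\ep r^{5/2}},\qquad |X|\le1 .
\end{align*}

\noindent\textbf{Step 1: The two functions nearly agree.}
Let $\varrho:=\max\{r,h/\sqrt\ep\}$. By \eqref{growth}, Lemma \ref{gap} applies at radius $\varrho$ with $H=C_*\ep\varrho$. If $\varrho=r$, it gives $|Z\cap B_r'|\le C_*\sqrt\ep\,r^n$. Otherwise $H=C_*\sqrt\ep\,h$, and $Z\cap B_r'$ is empty. In both cases $|\{v^+\ne v^-\}|\le1/N$.

\medskip\noindent\textbf{Step 2: Test functions.}
Suppose $\|\psi\|_{C^2}\le N^2$ and $\psi\ge v^+$ on $\overline B_1'$, with equality at $\bar X\in B'_{3/4}$. Let $0\le\chi\le1$ be a fixed cutoff function supported in $B_1'$ and equal to $1$ on $B'_{3/4}$. With $X=x/r$, set
\begin{align*}
\tilde\psi(x):=P_k(x)+\ep r^{5/2}\Big(\chi(X)\psi(X)+C_*\big(1-\chi(X)\big)|X|^{5/2}\Big).
\end{align*}
By \eqref{growth}, $\tilde\psi\ge u^+$ on $B_2'$ if $C_*$ is large, with equality at $r\bar X$. Also $\|\tilde\psi\|_{C^2(B_2')}\le C_*\ep$. Lemma \ref{visc} gives $\F[\tilde\psi](r\bar X)\ge0$. Comparing with $\F[P_k](0)=0$ by means of \eqref{lin}, we find
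\begin{align*}
0\le\ep r^{1/2}\Delta\psi(\bar X)+C_*\ep^{3/2}r^{1/2}+C\ep^2r.
\end{align*}
Thus $\Delta\psi(\bar X)\ge-C_*\sqrt\ep\ge-1/N$. The argument for $v^-$ is symmetric.

\medskip\noindent\textbf{Step 3: The next polynomial.}
Let $Q$ be the second order Taylor polynomial at $0$ of the harmonic function given by Lemma \ref{harm}. Its coefficients are bounded by $C$, and $\Delta Q=0$. By our choice of $\eta$ and $N$,
\begin{align*}
|v^\pm-Q|\le C\eta^3+CN^{-1/2}\le\tfrac12\eta^{5/2}\quad\text{on }\overline B'_\eta .
\end{align*}
Set $P_{k+1}:=P_k+\ep r^{5/2}Q(x/r)+b_{k+1}|x|^2$. By \eqref{lin}, there is a choice with $|b_{k+1}|\le C\ep^{3/2}r^{1/2}$ such that $\F[P_{k+1}](0)=0$. For small $\ep$ this completes the induction.

\medskip
The $P_k$ converge to a quadratic polynomial $P$ with $\F[P](0)=0$ and $|u^\pm-P|\le C\ep|x|^{5/2}$ on $B_2'$. Such an expansion holds uniformly at every point of $B_1'$, which proves the proposition.
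\end{proof}

\begin{corollary}\label{harnack}
Let two horizons be flat in the same chart, with graphs $u_0\le u_1$. Then
\begin{align*}
\|u_1-u_0\|_{C^1(B'_{1/2})}\le C\inf_{B'_{1/2}}(u_1-u_0).
\end{align*}
\end{corollary}

\begin{proof}
Subtract the equations $\F[u_i]=0$. The difference solves a linear, homogeneous, uniformly elliptic equation. Its leading coefficients are uniformly H\"older continuous, and its lower order coefficients are bounded. The claim follows from Harnack's inequality and the interior $W^{2,p}$ estimate \cite[Corollary 9.25, Theorem 9.11]{GT}.
\end{proof}

\section{Regularity of the optimal map -- Proof of Theorem \ref{main} and Corollary \ref{closed}}

We fix $\ep$ as in Section 5. We then choose $\delta$ so small that Proposition \ref{flat}, applied with a much smaller parameter $\ep'$, yields flatness in the sense of Section 5. Finally we choose $\lambda$ and $t_0$ by Lemma \ref{chart}. We may enlarge $O'$ slightly. By Propositions \ref{flat} and \ref{reg}, for every horizon the boundary $\partial A$ is a $C^{2,1/2}$ hypersurface over $O'$. Let $\omega_A$ be its outer normal.

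If a horizon passes through $(z,w)$, then $V(w)$ misses $A$ and touches it at $z$. Hence $z\in\partial A$ and, in a normalized chart,
\begin{align}
w=z+hY(z,\omega_A(z)).\label{formula}
\end{align}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Since $\rho_0>0$, each $x\in O'$ belongs to some pair $(x,y)\in\supp\pi$. Let $(x_i,y_i)$, $i=0,1$, be two such pairs with $|x_1-x_0|<\delta\lambda\ell$. Lift them to $(z_i,w_i)\in\Gamma$ with $z_i=(x_i,0)$, and use the chart centered at $z_0$.

Lemma \ref{exist} gives nested horizons through these pairs. Because they are nested, the two directions provided by Proposition \ref{flat} differ by at most $C\ep'^2$. So both horizons are flat in the same chart, with ordered graphs $u_0,u_1$. At $z_1'$ we have $|u_1-u_0|\le C|z_1-z_0|$. By Corollary \ref{harnack} and the $C^2$ bound,
\begin{align*}
|\nabla u_1(z_1')-\nabla u_0(z_0')|\le C|z_1-z_0|.
\end{align*}
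Now \eqref{formula} and \eqref{Y} give $|(w_1-z_1)-(w_0-z_0)|\le Ch|z_1-z_0|$. In the original coordinates this reads
\begin{align*}
|(y_1-x_1)-(y_0-x_0)|+|c(x_1,y_1)-c(x_0,y_0)|\le\frac{Ct}{\lambda\ell}|x_1-x_0|.
\end{align*}
Taking $x_1=x_0$ shows that $\supp\pi$ is a graph over $O'$. Since $O'$ is convex and $F'\ge1/C$, assertion (i) follows.

We record two consequences. First, a horizon passes through every $(z,w)\in\Gamma$ with $z\in\partial A$ over $O'$. Indeed, $z$ is a limit of points of $A^c$, their partners lie in $K$ by (H2), and $T$ is continuous. So \eqref{formula} holds all along $\partial A$. Second, $\omega_A(z)$ is the direction of the gradient in $z$ of $t^{-2}\sigma-G((s'-s)/t)^2$. Its $s$-component is therefore a positive multiple of $d(x,T(x))$.

\medskip
(ii) Let $x_0\in\Omega_+$ and take a horizon with $(x_0,0)\in\partial A$. Near this point $A=\{s\le-\varphi_0(x)\}$ with $\varphi_0\in C^{2,1/2}$. By \eqref{formula}, $T$ is $C^{1,1/2}$ near $x_0$. Let $w$ be the partner of $(x,-\varphi_0(x))$. Since $V(w)$ misses $A$, (H3) gives
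\begin{align}
\varphi_0(x)+c(x,T(x))\le\varphi_0(x')+c(x',T(x))\label{pot}
\end{align}
for all $x,x'$ in a small ball $B$ around $x_0$. Here $B$ is chosen with $B\times T(B)\Subset I^+$, so that $c$ is smooth there. Thus $d_x\varphi_0=-\partial_xc(x,T(x))$.

Let $\varphi$ be a weak Kantorovich potential. For $x$ in a set $D\subseteq B$ of full measure, $\varphi(x)$ is finite and \eqref{pot} holds for $\varphi$. Therefore
\begin{align*}
(\varphi-\varphi_0)(x')\ge(\varphi-\varphi_0)(x)-C_B|x'-x|^2\qquad(x\in D,\ x'\in B).
\end{align*}
It follows that $\varphi-\varphi_0$ equals a constant $a$ on $D$ and is at least $a$ on $B$. On the other hand, each function $\psi(y)-c(\cdot,y)$ is continuous on $J^-(y)\cap\Sigma_0$, and this set is the closure of its interior. Hence $\varphi(x')\le\limsup_{D\ni x\to x'}\varphi(x)$. So $\varphi=\varphi_0+a$ on $B$.

\medskip
(iii) Let $x_0\in\Omega_0$ and let $(A,K)$ be any horizon with a boundary point $z_0$ over $x_0$. Then $e_s$ is tangent to $\partial A$ at $z_0$. The translates $(A-ae_s,K-ae_s)$ are horizons contained in $A$, and for small $a>0$ they are flat in the same chart. Their graphs differ from that of $A$ by $O(a^2)$ at $z_0'$. By Corollary \ref{harnack} the same is true on $B'_{1/2}$. So $e_s$ is tangent to $\partial A$ over all of $B'_{1/2}$.

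Hence, in a ball of radius $\ell/C$ around $z_0$, the boundary $\partial A$ is a cylinder $S\times\R$, and $S$ has curvature at most $C/\ell$. For $x\in S$ the normal has no $s$-component, so $d(x,T(x))=0$. Moreover $T_xS$ is the kernel of $\partial_x\sigma(x,T(x))$ in $T_x\Sigma_0$. By the Gauss lemma, the null geodesic from $x$ to $T(x)$ is orthogonal to $S$. By (i) this field of hyperplanes is Lipschitz. Its integral hypersurfaces are thus locally unique, by uniqueness for ordinary differential equations.

Finally, if the densities are smooth, then $\F$ is smooth. Schauder estimates for $\F[u]=0$ show that all horizons are smooth, and the remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
(i) Cover $\Sigma$ by finitely many balls $O'$. Every optimal coupling is supported on a graph. Since the average of two optimal couplings is optimal, there is only one. For small $t$ the map $T$ is locally bi-Lipschitz and homotopic to the identity. It is therefore a covering of the connected manifold $\Sigma$ which is onto on fundamental groups, hence a homeomorphism.

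\medskip
(ii) If $d(x,T(x))>0$ everywhere, then $\supp\pi\subseteq I^+$. Conversely, suppose that $d(x_0,T(x_0))=0$ and that some coupling $\pi'$ is supported in $I^+$. Take a horizon with $(x_0,0)\in\partial A$. The set of $s$ with $(x_0,s)\in\partial A$ is closed, and it is open by the proof of Theorem \ref{main}(iii). So it is all of $\R$. Define
\begin{align*}
P:=\{x\mid\{x\}\times\R\subseteq A\},\qquad Q:=\{y\mid\{y\}\times\R\subseteq K^c\}.
\end{align*}
Then $P$ is closed, $Q$ is a Borel set and $x_0\in\partial P$. By (H2), $\nu(Q)\le\mu(P)$. By (H1), $x\in P$ and $x\ll y$ imply $y\in Q$. Thus $\pi'(P\times Q)=\mu(P)\ge\nu(Q)$, and so $\pi'(P^c\times Q)=0$.

As $\mu$ has full support, there are $(x_j,y_j)\in\supp\pi'$ with $x_j\to x_0$ and $y_j\notin Q$. A subsequence converges to a point $(x_0,y)\in\supp\pi'\subseteq I^+$. Then $x_0\ll y_j$ for large $j$, so $y_j\in Q$. This is a contradiction.

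Now assume $d(x,T(x))>0$ everywhere. By Theorem \ref{main}, $T$ is a $C^{1,1/2}$ diffeomorphism. Take a horizon with nonempty boundary. The $s$-component of its normal is bounded below, so $\partial A$ projects onto an open and closed subset of $\Sigma$. By (H3), $A=\{s\le-\varphi_0(x)\}$ with $\varphi_0\in C^{2,1/2}(\Sigma)$. Inequality \eqref{pot} then holds for all $x'\ll T(x)$, and by continuity for all $x'\le T(x)$. Hence $\varphi_0$ is a Kantorovich potential.
\end{proof}

\section{Dimension eight -- Proof of Theorem \ref{eight}}

It suffices to treat $n=8$. For $n>8$ we take the product with the identity coupling of the uniform measure on $[-1,1]^{n-8}$. This coupling is optimal, because projection to $\R^8$ does not decrease $d$. After a dilation $t=1$, causality means $|y-x|\le1$, and the unit ball becomes a ball $B_L$ with $L\to\infty$.

Write $x=(x^+,x^-)\in\R^4\times\R^4$, with $|x^+|=r\cos\vartheta$ and $|x^-|=r\sin\vartheta$. The $1$-Lipschitz function $b(x):=(|x^+|-|x^-|)/\sqrt2$ vanishes on the Simons cone. Put
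\begin{align*}
\mathcal D:=\{(x,y)\mid b(x)>-\tfrac12,\ b(y)<\tfrac12\}.
\end{align*}
We will construct a causal coupling of Lebesgue measure with itself which gives finite mass to $\mathcal D$. No translation does so.

\medskip\noindent\textbf{Step 1: A vector field.}
Let $f:=r^{7/2}\cos2\vartheta$, which has the sign of $b$, and let $X:=\nabla f/|\nabla f|$. Using the volume element $r^7\sin^32\vartheta\,dr\,d\vartheta$, one computes
\begin{align*}
\dv X=\frac{\cos2\vartheta}{r}\cdot\frac{\frac{833}{8}\cos^22\vartheta+\sin^22\vartheta}{\big(\frac{49}{4}\cos^22\vartheta+4\sin^22\vartheta\big)^{3/2}} .
\end{align*}
For large $r$ let $J:=\log\det(I+\frac12DX)-\log\det(I-\frac12DX)$. The function $J-\dv X$ has gradient $O(r^{-4})$. It is invariant under $O(4)\times O(4)$ and odd under $x^+\leftrightarrow x^-$, so it vanishes on the cone. Hence it is $O(r^{-3}|\cos2\vartheta|)$, and $J$ has the sign of $b$ for $r\ge r_0$.

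For $r_0$ large and $r\ge r_0$, the two numbers
\begin{align}
b\big(x\pm\tfrac12X(x)\big)\mp\tfrac12\label{sign}
\end{align}
also have the sign of $b(x)$. This is clear if $|b(x)|>1$. If $|b(x)|\le1$, then $|X-\nabla b|\le C|b|/r$. Since $b$ is linear in $(|x^+|,|x^-|)$, the numbers \eqref{sign} equal $b(x)+O(b(x)^2/r^2)$.

\medskip\noindent\textbf{Step 2: A coupling.}
Cut off $X$ inside $B_{r_0}$ so that $|X|,|DX|\le1$. Then $S(x-\frac12X(x)):=x+\frac12X(x)$ defines a diffeomorphism $S$ of $\R^8$ with $|S-\Id|\le1$. Let $r_1:=r_0+1$. Note that $\langle x,X\rangle$ has the sign of $b$, by homogeneity of $f$. So Step 1 gives, for $|x|\ge r_1$,
\begin{align*}
b(x)>-\tfrac12\ &\Longrightarrow\ b(Sx)>\tfrac12,\quad |Sx|>|x|,\quad\det DS(x)\ge1,\\
b(x)<\tfrac12\ &\Longrightarrow\ b(S^{-1}x)<-\tfrac12,\quad |S^{-1}x|>|x|,\quad\det DS^{-1}(x)\ge1 .
\end{align*}
Let $D:=\{|b|<\frac12\}\setminus B_{r_1}$ and let $\mathcal L$ be Lebesgue measure. The sets $S^j(D)$, $j\in\mathbb Z$, are pairwise disjoint. The measure $\varrho:=\sum_j(S^j)_\#(1_D\mathcal L)$ is $S$-invariant and satisfies $\varrho\le\mathcal L$. Therefore
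\begin{align*}
\pi^0:=(\Id\times S)_\#\varrho+(\Id\times\Id)_\#(\mathcal L-\varrho)
\end{align*}
is a causal coupling of $\mathcal L$ with itself. The first summand gives no mass to $\mathcal D$. The second gives it mass at most $|B_{r_1}|$, because $\varrho=\mathcal L$ on $D$.

\medskip\noindent\textbf{Step 3: Conclusion.}
Restrict $\pi^0$ to $\{|x|<L+1\}$. The marginals $\mu_L,\nu_L$ are absolutely continuous and equal to $\mathcal L$ on $B_L$. Let $\pi_L$ be an optimal coupling between them. For any causal coupling, the events $\{b(x)\le-\frac12\}$ and $\{b(y)\ge\frac12\}$ are almost surely disjoint. So the mass of $\mathcal D$ depends only on the marginals, and $\pi_L(\mathcal D)\le|B_{r_1}|$.

Suppose that, along a sequence $L\to\infty$, the coupling $\pi_L$ is induced over $B_{L/2}$ by a map $T_L$ with $\Lip(T_L-\Id)\to0$. A subsequence of $T_L-\Id$ converges locally uniformly to a constant vector $v$. By Fatou's lemma,
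\begin{align*}
\big|\{x\mid b(x)>-\tfrac12,\ b(x+v)<\tfrac12\}\big|\le|B_{r_1}|.
\end{align*}
Since $\nabla b$ is odd, there is an open set of rays of the cone on which $\langle\nabla b,v\rangle<\frac14$. Far out along these rays, the set above contains the layer $\{-\frac12<b<0\}$. It therefore has infinite measure, a contradiction. Normalizing the masses and undoing the dilation proves the theorem.\qed

\section{Appendix}

\subsection{A Bernstein theorem for monotone minimizers}

Let $\Psi$ be the support function of a smooth, uniformly convex body with $0$ in its interior. For a $\Psi$-minimizer $E$, we let $\partial E$ be the support of $D1_E$. We use the following standard facts \cite{Almgren,SS,DM}.

\begin{enumerate}[(M1)]
\item Both $E$ and $E^c$ occupy a fixed fraction of each ball centered on $\partial E$. Every sequence of minimizers has a subsequence converging to a minimizer in $L^1_{loc}$, and the boundaries converge locally in the Hausdorff sense.
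\item There is $\ep_1>0$ with the following property. Call $E$ \emph{flat at scale $r$} around $z\in\partial E$ if, in $B_r(z)$, it agrees with a half-space through $z$ outside the $\ep_1r$-neighborhood of the bounding plane. Then $\partial E\cap B_{r/2}(z)$ is a smooth graph, with scale invariant bounds on all derivatives. In particular, $\partial E$ is smooth near all points of $\partial^*E$, and these are $\mathcal H^{m-1}$-almost all points of $\partial E$.
\item If $E$ contains, or is contained in, a half-space $H$ and $\partial E\cap\partial H\ne\emptyset$, then $\partial H\subseteq\partial E$. This is the strong maximum principle, obtained by comparison with Hopf's barrier; see also \cite{SW}.
\end{enumerate}

By (M2), a minimizer which is flat at arbitrarily large scales is a half-space.

\begin{lemma}\label{half}
Let $E$ be a $\Psi$-minimizer with $\partial E\ne\emptyset$. If $E$ contains, or is contained in, a half-space, then $E$ is a half-space.
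\end{lemma}

\begin{proof}
Passing to the complement, and to $\Psi(-\,\cdot)$, we may assume that $E$ contains a half-space. A blow-down $E_\infty$ contains a half-space $H$ with $0\in\partial E_\infty\cap\partial H$. By (M3), $\partial H\subseteq\partial E_\infty$. By (M2), $E_\infty=H$ near almost every point of $\partial H$.

Let $D:=E_\infty\setminus H$ and write $P_\Psi$ for the $\Psi$-perimeter. Then $P_\Psi(E_\infty)=P_\Psi(H)+P_\Psi(D)$ locally. If $D'$ is a compact perturbation of $D$, then $P_\Psi(E_\infty)\le P_\Psi(H\cup D')\le P_\Psi(H)+P_\Psi(D')$. So $D$ is a minimizer. It lies in $H^c$, and its boundary misses almost every point of $\partial H$. By (M3) it misses all of them. Thus $E_\infty=H$ near $0$, and $E$ is flat at arbitrarily large scales.
\end{proof}

The next result is in the spirit of Simon's extensions of Bernstein's theorem \cite{Simon}. For general $\Psi$ it is false already when $n=4$ \cite{MY}.

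\begin{proposition}\label{bernstein}
Let $n\le7$ and suppose that $\Psi(\cdot,0)$ is a Euclidean norm on $\R^n$. Let $E\subseteq\R^n\times\R$ be a $\Psi$-minimizer with $\partial E\ne\emptyset$ and $E-ae_s\subseteq E$ for all $a>0$. Then $E$ is a half-space.
\end{proposition}

\begin{proof}
On the smooth part of $\partial E$, the function $\omega_s:=\langle\omega_E,e_s\rangle$ is nonnegative and solves the linearized equation. If it vanishes at a point, it vanishes nearby.

\medskip\noindent\textbf{Step 1:} \emph{If $\omega_s$ vanishes at a smooth point, then $E$ is a half-space.}

Let this point be the origin. Near it, $E$ is a cylinder over a smooth domain $D\subseteq\R^n$. By monotonicity, $E\supseteq(D\cap B_\varrho)\times(-\infty,0]$ for some $\varrho>0$. If $(0,s)\in\partial E$ with $s<0$, every blow-up of $E$ at this point contains the tangent half-space of $D\times\R$. By Lemma \ref{half} it equals this half-space. So $(0,s)$ is a smooth point with $\omega_s=0$, and $E$ is a cylinder near it. It follows that $\{0\}\times(-\infty,0]\subseteq\partial E$.

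As $a\to\infty$, the sets $E+ae_s$ increase to a minimizer $P\times\R\supseteq E$ with $0\in\partial P$. Then $P$ minimizes the Euclidean perimeter in $\R^n$. By Simons' theorem \cite{Simons}, \cite[Chapter 17]{Giusti}, $P$ is a half-space, since $n\le7$. Lemma \ref{half} now applies.

\medskip\noindent\textbf{Step 2:} \emph{If $E$ is not a half-space, then $\omega_s$ is bounded below by a positive constant.}

Otherwise choose smooth points $z_k$ with $\omega_s(z_k)\to0$. The set of scales at which $E$ is flat around $z_k$ is nonempty and bounded. Translating and dilating, we obtain minimizers $E_k$ which are flat at scale $1$ around $0$, but not at scale $2$. By (M1) and (M2), a subsequence converges to a monotone minimizer which is smooth near $0$ and has $\omega_s(0)=0$. By Step 1 this limit is a half-space. Then $E_k$ is flat at scale $2$ for large $k$, a contradiction.

\medskip\noindent\textbf{Step 3:} If $\omega_s$ is bounded below, then $E$ is the subgraph of a Lipschitz function on $\R^n$. The partial derivatives of this function are bounded solutions of a uniformly elliptic equation in divergence form. They are constant by Moser's Harnack inequality \cite[Chapter 8]{GT}.
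\end{proof}

\subsection{Harmonic approximation of a pair of functions}

\begin{lemma}\label{harm}
Let $N$ be large, depending on $n$. Let $v^-\le v^+$ map $\overline B_1\subseteq\R^n$ to $[-1,1]$, with $v^+$ upper and $v^-$ lower semicontinuous, and $|\{v^+\ne v^-\}|\le1/N$. Assume that, whenever $\|\psi\|_{C^2(\overline B_1)}\le N^2$ and $\psi\ge v^+$ on $\overline B_1$ with equality at a point of $B_{3/4}$, we have $\Delta\psi\ge-1/N$ at that point. Assume the symmetric property for $v^-$. Then there is a harmonic function $H$ on $B_{1/2}$ with $|H|\le1$ and $|v^\pm-H|\le CN^{-1/2}$.
\end{lemma}

\begin{proof}
Let $\bar v(x):=\max_y\big(v^+(y)-\frac N2|x-y|^2\big)$. This function is semiconvex. Let $x\in B_{5/8}$ be a point of twice differentiability, and put $p:=\nabla\bar v(x)$ and $S:=D^2\bar v(x)\ge-NI$. The maximum is attained at $y=y(x)=x+p/N$, and $|y-x|\le2N^{-1/2}$.

We use the inequality $v^+(y+\xi)\le\bar v(x+\zeta)+\frac N2|y+\xi-x-\zeta|^2$. For $\zeta=0$ it gives the global bound
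\begin{align}
v^+(y+\xi)\le v^+(y)+\langle p,\xi\rangle+\tfrac N2|\xi|^2.\label{glob}
\end{align}
For small $\zeta$ it gives
\begin{align*}
v^+(y+\xi)\le v^+(y)+\langle p,\xi\rangle+\tfrac12\big(\langle S\zeta,\zeta\rangle+N|\xi-\zeta|^2\big)+o(|\zeta|^2).
\end{align*}
Let $S_i$ be the eigenvalues of $S$, and put $M_i:=NS_i/(N+S_i)\in[-\infty,N)$. We choose $\zeta$ linear in $\xi$ and nearly optimal in each eigendirection. This shows that, for any $a\in(0,1)$, the quadratic polynomial with gradient $p$ and Hessian eigenvalues $\max\{M_i,-nN\}+a$ touches $v^+$ from above near $y$.

Glue this polynomial to the right side of \eqref{glob} with a cutoff function at a small scale around $y$. The result touches $v^+$ from above on $\overline B_1$ and has $C^2$ norm at most $CN\le N^2$. Hence $\sum_i\max\{M_i,-nN\}\ge-1/N$. As $M_i<N$, this forces $M_i>-nN$ for all $i$, and so $\sum_iM_i\ge-1/N$. Since $S_i\ge M_i$, and by the inequality between arithmetic and geometric means,
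\begin{align*}
\Delta\bar v(x)\ge-\frac1N,\qquad\det Dy(x)=\prod_i\Big(1-\frac{M_i}N\Big)^{-1}\ge1-\frac1{N^2}.
\end{align*}
By semiconvexity, the first inequality also holds in distributions on $B_{5/8}$.

The map $y$ is the gradient of a convex function, and it is injective on the set where its derivative exists and is invertible. Also $v^+(y(x))\ge\bar v(x)$. The area formula \cite[Lemma 5.5.3]{AGS} gives
\begin{align*}
(1-N^{-2})\int_{B_{5/8}}(1+\bar v)\le\int_{B_{5/8+2N^{-1/2}}}(1+v^+).
\end{align*}
Thus $\int_{B_{5/8}}(\bar v-v^+)\le CN^{-1/2}$.

In the same way, the inf-convolution $\underline v$ of $v^-$ satisfies $\Delta\underline v\le1/N$ and $\int_{B_{5/8}}(v^--\underline v)\le CN^{-1/2}$. So $\bar v-\underline v$ is nonnegative, has Laplacian at least $-2/N$, and has integral at most $CN^{-1/2}$. By the mean value inequality it is at most $CN^{-1/2}$ on $\overline B_{1/2}$. Let $H$ be harmonic in $B_{1/2}$ with boundary values $\bar v$. The maximum principle yields
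\begin{align*}
H-CN^{-1/2}\le\underline v\le v^-\le v^+\le\bar v\le H+C/N. &\qedhere
\end{align*}
\end{proof}

\end{document}
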